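\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\le{\leqslant}\def\ge{\geqslant}\def\eps{\varepsilon}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}

\begin{document}
\title[Waring's problem for intermediate powers]{Rectangles of large values and Waring's problem for intermediate powers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Write $G(k)$ for the number of positive $k$th powers needed to represent all large integers. We prove that $G(12)\le 52$, $G(13)\le 56$, $G(14)\le 61$, $G(15)\le 65$, and that $G(k)\le 5k-10$ for $16\le k\le 20$.
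\end{abstract}
\maketitle

\section{Introduction}
Let $G(k)$ be the smallest $s$ for which all but finitely many natural numbers are sums of $s$ or fewer $k$th powers of natural numbers. We bound $G(k)$ by studying the additive structure of the set on which a smooth Weyl sum is large.

\begin{theorem}\label{main}
For $12\le k\le 20$, the bound $G(k)\le H(k)$ holds with $H(k)$ as in Table \ref{tab1}.
\end{theorem}

\begin{table}[h]
\centering
\begin{tabular}{lccccccccc}
\toprule
$k$&12&13&14&15&16&17&18&19&20\\
\midrule
$H(k)$&52&56&61&65&70&75&80&85&90\\
\midrule
Wooley \cite{W16}&72&81&90&99&108\\
Br\"udern and Wooley \cite{BW}&&&89&97&105&113&121&129&137\\
Davidson and Wooley \cite{DW}&56&62&68&74&85&86&92&98&104\\
\bottomrule
\end{tabular}\\[6pt]
\caption{New and earlier bounds for $G(k)$}\label{tab1}
\end{table}

The last row follows the recent proof by Chow and Dietmann \cite{CD} that $G(k)\ll k$, and its refinement by Davidson \cite{D}. The entries in that row hold over every number field, so the one for $k=16$ may overstate what the method of \cite{DW} needs over $\mathbb Q$. One expects that $G(16)=64$, and our argument falls six variables short of this. We make no claim for $k\le 11$.

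We work in the framework of \cite{CD}. When a smooth Weyl sum is large at $\alpha$, a shorter one is large at $m^k\alpha$ for many $m$, and one counts the large values in a fibre of the map $\alpha\mapsto m^k\alpha$. Chow and Dietmann do this by the Hal\'asz--Montgomery method. In \S4 we use two multipliers with a large common factor, so that the large values lie in a rectangle. Once one side of the rectangle is known to be short, we can handle a larger modulus than before. We bound that side by a form of Wooley's repeated efficient differencing \cite{W92}, which builds on Vaughan's iterative method \cite{V89}.

This process slows down as the exponents approach their conjectured values. We finish in \S5 by comparing large values that belong to different multipliers. An estimate involving two moduli, due to Wooley, is already an ingredient of \cite{DW}, and we claim no priority for the use of two moduli as such. The exponential sum estimates are collected in \S3, and the theorem is deduced in \S6.

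We write $e(z)=e^{2\pi iz}$ and $\T=\mathbb R/\Z$. The measure of $E\subseteq\T$ is $|E|$, and $[\theta]$ is the integer part of $\theta$. Throughout, $12\le k\le 20$ and $\eta=2^{2-k}$.

\section{Preliminaries}
Our generating function is a variant of that in \cite{CD}. Let $J$ be a large integer, let $P$ be large in terms of $J$, and define $M$ by $P=M^{J+1/2}$. Constants implied by $\ll$ may depend on $J$. For $1\le i\le J$, the $i$th \emph{pool} is the set of primes $p$ with
$$M^{1+(i-1)/(4J^2)}<p\le M^{1+i/(4J^2)}.$$
A random prime is drawn from a pool with probability proportional to $1/p$. By Mertens' theorem this probability is $\asymp 1/p$. A \emph{modulus} is a squarefree product of $O_J(1)$ primes from the pools.

A \emph{scale} is a number $Y=P/m_0$, where $m_0$ is a product, possibly empty, of primes from distinct pools. The other pools are called \emph{free}. With $m$ the product of independent random primes, one from each free pool, put
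$$F_Y(\alpha)=\mathbb E_m\,\frac mY\sum_{z\le Y/m}e(\alpha(mz)^k)=\frac1Y\sum_{x\le Y}\omega(x)e(\alpha x^k).$$
Here $M^{1/4}\le Y/m\le M^{1/2}$. Hence $|F_Y|\le1$ and $0\le\omega(x)\ll1$, and $\omega(x)=0$ if $x$ has a prime factor in a pool that is not free. For a random prime $p$ from any free pool,
\begin{equation}\label{mart}
F_Y(\alpha)=\mathbb E_p\,F_{Y/p}(p^k\alpha).
\end{equation}
We write $F_Y^Q$ for the sum $F_Y$ restricted to $(x,Q)=1$, and put
$$E_Y(W)=\{\alpha\in\T:|F_Y(\alpha)|\ge 1/W\}.$$
The \emph{$m$-fibre} of $\alpha$ is $\alpha+m^{-k}\Z\subset\T$. If a set $E$ has at most $U$ points in each $m$-fibre, and $m^kE\subseteq E'$, then
\begin{equation}\label{fib}
|E|\le Um^{-k}|E'|.
\end{equation}

A pair $(s,\Delta)$ with $\Delta\ge0$ is \emph{attainable} if, for each $\eps>0$, all large $J$ and all $P$ large in terms of $J$, one has
\begin{equation}\label{att}
|E_Y(W)|\le P^\eps Y^{\Delta-k}W^s
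\end{equation}
for every scale $Y$ and every $W>0$. Suppose that $s$ is even and that $\Delta_s$ is an admissible exponent in the usual sense. Thus the $s$th moment of the Weyl sum over the $R$-smooth numbers up to $Y$ is $O(P^\eps Y^{s-k+\Delta_s})$ when $Y\le P$ and $R$ is a small power of $P$ (see \cite[Lemma 2.1]{BW}). Since $\omega$ is bounded and supported on $M^2$-smooth numbers, orthogonality shows that $(s,\Delta_s)$ is attainable.

We shall establish new pairs by contradiction. If \eqref{att} fails, we call $(Y,W)$ a \emph{minimal counterexample} when it violates \eqref{att} with $Y$ as small as possible. Then $W\ge1$ and $Y>P^{\eps/k}$. In this situation we take $\delta>0$ small in terms of $\eps$ and the exponents under discussion. We take $J\ge1/\delta$ so large that $M\le Y^\delta$, and that a pair already known to be attainable satisfies \eqref{att} at all scales with $P^{\delta\eps/k}$ in place of $P^\eps$. The notation $A\lesssim B$ means $A\ll Y^{C\delta}B$, with $C$ independent of $\eps$, $\delta$ and $J$, and $A\approx B$ means $A\lesssim B\lesssim A$.

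\begin{lemma}\label{coprime}
Let $(Y,W)$ be a minimal counterexample for $(s,\Delta)$, where $s\ge 2k-2$. There is a set $E\subseteq E_Y(W)$ with $|E|\ge\frac12|E_Y(W)|$ such that $|F_Y^Q(\alpha)|\ge 1/(2W)$ for all $\alpha\in E$ and all moduli $Q$.
\end{lemma}

\begin{proof}
Let $d>1$ run over the products of primes from distinct free pools. Remove all $\alpha$ for which $|F_{Y/d}(d^k\alpha)|\ge d^{3/4}/W$ for some $d$. By minimality, the measure removed is at most
$$P^\eps Y^{\Delta-k}W^s\sum_{d>M}d^{k-3s/4}\le\tfrac12|E_Y(W)|.$$
By inclusion and exclusion, $F_Y(\alpha)-F_Y^Q(\alpha)$ is a combination of $O(1)$ sums $F_{Y/d}(d^k\alpha)$ with coefficients $O(1/d)$. On the remaining set it is therefore $O(M^{-1/4}/W)$.
\end{proof}

\begin{lemma}\label{step}
Let $Z$ be a scale, let $V\le P$, and suppose that $|F_Z(\beta)|\ge1/V$. For any free pool there is a power of two $K\in[1,M^2]$ such that $|F_{Z/p}(p^k\beta)|\ge K/(2V)$ with probability $\gg 1/(K\log P)$.
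\end{lemma}

\begin{proof}
A dyadic dissection of \eqref{mart} gives the conclusion without the restriction $K\le M^2$. A single prime has probability $\gg M^{-2}$, so a larger $K$ may be replaced by a power of two in $(M^2/2,M^2]$.
\end{proof}

\section{Exponential sums}
Let $m$ be a modulus, and let $\Psi\in\Z[z]$ have degree $d\le k$. Let $\cZ$ be a set of integers defined by conditions $z\bmod p\in\cZ_p$ for $p\mid m$. We call $(\Psi,\cZ)$ \emph{regular} modulo $m$ if none of $\Psi',\dots,\Psi^{(d)}$ has a zero modulo $p$ on $\cZ_p$, for any $p\mid m$. An example is $z^k$ on the integers coprime to $m$.

The set $\cZ$ in a regular pair splits into $O(1)$ sets $\cC$ of the same shape, called \emph{colours}, such that each of $\Psi,\dots,\Psi^{(d-1)}$ is injective modulo $p$ on every $\cC_p$. For an integer $H\ne0$, the pair
$$\Psi_H(z)=\frac{\Psi(z+H)-\Psi(z)}H,\qquad \cC_H=\cC\cap(\cC-H)$$
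is again regular. This follows from injectivity when $p\nmid H$, and from $\Psi_H\equiv\Psi'\pmod p$ when $p\mid H$.

Let $q\mid m^k$. By Hensel's lemma, $\Psi(z)\bmod q$ determines $z\bmod q$ on a colour. So for any integer $\nu\ne0$ and any finitely supported $\omega$ on $\cC$, Parseval's identity and Cauchy's inequality give
\begin{equation}\label{pars}
\sum_{a\bmod q}\Bigl|\sum_z\omega(z)e\bigl((\beta+a/q)\nu\Psi(z)\bigr)\Bigr|^2
\le(\nu,q)\,q\sum_{r\bmod q}\Bigl|\sum_{z\equiv r\,(q)}\omega(z)e(\beta\nu\Psi(z))\Bigr|^2.
\end{equation}
We also note that $\sum_{h\le H}(h,q)\ll H$, because $q$ has $O(1)$ divisors.

Let $q^\sharp$ be the product of the prime powers $p^j\Vert q$ with $j\ge2$, and put
$$\mu(\sigma)=\max\{2-2\sigma,\,3-6\sigma\}\qquad(0<\sigma<1).$$
In this section $Y^{1/2}\le Z\le Y$. The next lemma is an instance of the $q$-analogue of van der Corput's method (compare \cite{HB}).

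\begin{lemma}\label{weyl}
Let $(\Psi,\cZ)$ be regular modulo $m$ and of degree at least $3$. Let $q\mid m^k$ with $q^\sharp>1$, and let $(a,q)=1$. Let $S$ be the sum of $e(a\Psi(z)/q)$ over those $z\in\cZ$ in an interval of length at most $Z$. Then $S\lesssim m(q^\sharp)^{1/2}$. If $m^k\lesssim Z^{\mu(\sigma)}$, then $S\lesssim Z^{1-\sigma}$.
\end{lemma}

\begin{proof}
The summand, including the indicator of $\cZ$, has period $Q=\operatorname{lcm}(q,m)$. Its normalised Fourier coefficients modulo $Q$ factor over the primes, and each factor is at most $1$ in size. If $p^j\Vert q$ with $j\ge2$, then $p$-adic stationary phase shows that the factor at $p$ is $O(p^{-j/2})$, since $\Psi''$ is a unit. This factor vanishes at frequency zero, since $\Psi'$ is a unit. Completion therefore gives
\begin{equation}\label{pv}
S\ll Q(q^\sharp)^{-1/2}\log P,
\end{equation}
and this needs only degree at least $2$. The first claim follows. So does the second when $\sigma\ge1/4$, because $Q(q^\sharp)^{-1/2}\le m^{k/2}$.

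Let $\sigma<1/4$. Since $k\ge12$, we have $m\lesssim Z^{1/4}$, and the first claim suffices if $q^\sharp\le Z^{4\sigma}$. Otherwise there is a coprime factorisation $Q=Q_1Q_2$ with
$$Q_2\mid q^\sharp,\qquad Z^{4\sigma}\lesssim Q_2\lesssim Z^{2-4\sigma},\qquad Q_1\lesssim Z^{1-2\sigma}.$$
Indeed, take $Q_2=q^\sharp$ if this is at most $Z^{2-4\sigma}$, and $Q_2\approx Z^{2-4\sigma}$ if not.

Split $S$ into colours at the primes of $Q_2$ and into classes modulo $Q_1$, and apply Cauchy's inequality. The phase and the conditions belonging to $Q_1$ are constant on each class, and so they disappear. Thus, for some colour $\cC$ and some $a_2$ coprime to $Q_2$,
$$|S|^2\ll Q_1Z+Q_1\sum_{1\le h\le Z/Q_1}\Bigl|\sum_{z\in\cC_{hQ_1}}e\bigl(a_2h\Psi_{hQ_1}(z)/Q_2\bigr)\Bigr|,$$
where $z$ lies in an interval. By \eqref{pv}, the inner sum is $\lesssim Q_2^{1/2}$ unless $Q_2/(Q_2,h)$ is squarefree. In that case $h$ is a multiple of $Q_2/\prod_{p\mid Q_2}p\ge Q_2^{1/2}$. Hence
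$$|S|^2\lesssim Q_1Z+ZQ_2^{1/2}+Z^2Q_2^{-1/2}\lesssim Z^{2-2\sigma}.$$
\end{proof}

\begin{lemma}\label{sieve}
Let $(\Psi,\cZ)$ be as in Lemma \ref{weyl}, with $m^k\lesssim Z^{\mu(\sigma)}$. For complex numbers $\xi_a$, one has
$$\frac1Z\sum_{z\le Z,\ z\in\cZ}\Bigl|\sum_{a\bmod m^k}\xi_ae(a\Psi(z)/m^k)\Bigr|^2\lesssim\sum_a|\xi_a|^2+Z^{-\sigma}\Bigl(\sum_a|\xi_a|\Bigr)^2.$$
\end{lemma}

\begin{proof}
Expand the square, and apply Lemma \ref{weyl} to the pairs with $a\not\equiv a'\pmod{m^{k-1}}$. What remains is a sum of expressions of the original form, each with $a$ confined to one class modulo $m^{k-1}$. Since $m\le Z$ and $\Psi$ takes each value modulo $m$ at most $O(1)$ times, Parseval's identity modulo $m$ bounds their total by $O(\sum|\xi_a|^2)$.
\end{proof}

By a \emph{sum of length $Z$} we mean $F(\beta)=Z^{-1}\sum_{z\le Z}\omega(z)e(\beta z^k)$ with $\omega\ll1$. It is \emph{prime to $m$} if $\omega$ is supported on the integers coprime to $m$. The next lemma is our estimate for rectangles.

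\begin{lemma}\label{rect}
Let $q_0,q_1,q_2$ be the $k$th powers of pairwise coprime moduli, with $q_1,q_2\lesssim Y^{\mu(\sigma)}$. Let $F$ be a sum of length $Y$ prime to $q_0q_1q_2$. For $i=1,2$, let $\cA_i$ be a set of $n_i$ residues modulo $q_i$. Then
$$\sum_{a_0\bmod q_0}\sum_{a_1\in\cA_1}\sum_{a_2\in\cA_2}\Bigl|F\Bigl(\alpha+\sum_{i=0}^2\frac{a_i}{q_i}\Bigr)\Bigr|^2
\lesssim\frac{n_1n_2q_0}{Y}+\prod_{i=1}^2\bigl(n_i+n_i^2Y^{-\sigma}\bigr)^{1/2}.$$
\end{lemma}

\begin{proof}
We may suppose that $F$ is supported on one colour $\cC$ for $\Psi(z)=z^k$. Apply \eqref{pars} to the sum over $a_0$, expand the square, and sum over $a_1$ and $a_2$. The diagonal gives the first term. The rest is
$$\ll\frac{q_0}{Y^2}\sum_{1\le h\le Y/q_0}\ \sum_{z\le Y,\ z\in\cC_{hq_0}}\ \prod_{i=1}^2\Bigl|\sum_{a\in\cA_i}e\bigl(ahq_0\Psi_{hq_0}(z)/q_i\bigr)\Bigr|.$$
Apply Cauchy's inequality, and in the $i$th factor keep only the conditions on $z$ at the primes of $q_i$. Each residue $ahq_0\bmod q_i$ arises from at most $(h,q_i)$ values of $a$. So Lemma \ref{sieve} bounds the mean square over $z$ by $\lesssim(h,q_i)n_i+n_i^2Y^{-\sigma}$. Now sum over $h$.
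\end{proof}

\begin{lemma}\label{diff}
Let $m_1,\dots,m_k$ be pairwise coprime moduli with $m_i^k\le Z/H$, and let $F$ be a sum of length $Z$ prime to all of them. Suppose that $|F|\ge1/W$ on a set $X$ of $N_0\ge1$ points, and that $X$ meets at most $N_i$ of the $m_1\cdots m_i$-fibres, where
$$N_0\ge U_1N_1,\qquad N_{i-1}\ge UN_i\quad(2\le i\le k).$$
Put $V=W^2/U_1$. If $H/V$ exceeds a suitable constant, then $U\ll V^{1+\eta}$.
\end{lemma}

\begin{proof}
Write $q_i=m_i^k$. Split $F$ into colours and difference with step $h_1q_1$, then split into colours and difference with step $h_2q_2$, and so on, with $1\le h_j\le Z/q_j$. After $i$ steps we have sums $S_{\mathbf h}(\beta)$, normalised by $Z^{-1}$, with bounded coefficients. Their phases are $\beta h_1q_1\cdots h_iq_i\Psi(z)$, where $\Psi$ is regular of degree $k-i$ on their support. Put $\Phi_0=|F|$ and
$$\Phi_i(\beta)=\sum_{\text{colours}}\ \sum_{h_1,\dots,h_i}\ \prod_{j\le i}\frac{q_j\,(h_1\cdots h_{j-1},q_j)}{Z}\ |S_{\mathbf h}(\beta)|.$$
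The product of greatest common divisors is at most $\prod_j(h_j,q_1\cdots q_k)$, so the weights have total mass $O(1)$. Thus $\Phi_i\ll1$. Also $\Phi_i$ is constant on $m_1\cdots m_i$-fibres, and Cauchy's inequality with \eqref{pars} gives
$$\sum_{a\bmod q_i}\Phi_{i-1}(\beta+a/q_i)^2\ll H^{-1}+\Phi_i(\beta).$$
Let $N_i\phi_i$ be the sum of $\Phi_i$ over the $m_1\cdots m_i$-fibres that meet $X$. Then $\phi_0\ge1/W$, and another application of Cauchy's inequality yields
$$(N_{i-1}/N_i)\phi_{i-1}^2\ll H^{-1}+\phi_i.$$
Hence $\phi_1\gg1/V$, and in particular $V\gg1$. We may suppose that $U/V$ is large. By induction the term $H^{-1}$ is then always negligible, and $U\phi_i\gg(U\phi_{i-1})^2$ for $i\ge2$. It follows that $(U/V)^{2^{k-1}}\ll U\phi_k\ll U$, which proves the lemma.
\end{proof}

\section{The minor arc contribution, I: rectangles}
We first show that most fibres are small after a suitable pruning.

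\begin{lemma}\label{light}
Let $c_1$ be a modulus, and let $c_2$ be a product of independent random primes from distinct pools, none of which contains a factor of $c_1$. Suppose that always $c_1^k,c_2^k\le Z/H$. Let $F$ be a sum of length $Z$ prime to every $c_1c_2$, and put $\cE=\{\beta:|F(\beta)|\ge1/W\}$. With $C_0$ a large constant, let $\cE^*$ consist of those $\beta\in\cE$ whose $c_1$-fibre contains at least $C_0W^2/H$ points of $\cE$.

For $0<\tau\le1$ there are sets $\cL(c_2)\subseteq\cE$ with the following properties. Each $\beta\in\cE^*$ lies in $\cL(c_2)$ with probability at least $1-\tau$. Each $c_1c_2$-fibre contains $\lesssim W^2Z^\eta\tau^{-k}$ points of $\cL(c_2)$.
\end{lemma}

\begin{proof}
By dyadic dissection, it suffices to treat those $\beta\in\cE^*$ whose $c_1$-fibre contains between $U_1$ and $2U_1$ points of $\cE$. Let $\cF_0$ be their image under multiplication by $c_1^k$. Put $V=W^2/U_1$ and $U=CVZ^\eta$, with $C$ a large constant. Say that $c_2$ is \emph{rich} for a point of $\cF_i$ if the $c_2$-fibre of that point contains at least $U\tau^{-k}$ points of $\cF_i$. Let $\cF_{i+1}$ consist of the points of $\cF_i$ for which this has probability greater than $\tau$.

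We claim that $\cF_{k-1}$ is empty. If not, let $X_k$ consist of one of its points. Suppose that $i\ge2$, and that $X_i\subseteq\cF_{i-1}$ is a set of $N_i$ points lying in one $r$-fibre, for some modulus $r$. There are $O(1)$ divisors $g$ of $r$, and $g\mid c_2$ has probability $O(1/g)$. By averaging, there is a choice $c_2^{(i)}$, with $(c_2^{(i)},r)=g$ say, that is rich for $\gg\tau gN_i$ points of $X_i$. In particular $g\ll1/\tau$.

Let $X_{i-1}$ be the set of points of $\cF_{i-2}$ in the $c_2^{(i)}$-fibres of these points. Each such fibre meets $X_i$ at most $g^k$ times, so
$$N_{i-1}\gg(\tau g)^{1-k}UN_i\gg UN_i.$$
We arrive at $X_1\subseteq\cF_0$, whose preimage $X$ in $\cE$ has at least $U_1N_1$ points. Define $m_1=c_1$ and $m_2\cdots m_i=\operatorname{lcm}(c_2^{(2)},\dots,c_2^{(i)})$. Then $X$ meets at most $N_i$ of the $m_1\cdots m_i$-fibres. Lemma \ref{diff} gives $U\ll V^{1+\eta}\le VZ^\eta$, which is false for large $C$. This proves the claim.

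Each $\beta$ under consideration thus has $c_1^k\beta\in\cF_i\setminus\cF_{i+1}$ for some $i<k-1$. Put $\beta$ in $\cL(c_2)$ when $c_2$ is not rich for $c_1^k\beta$ in $\cF_i$. A $c_1c_2$-fibre then contains at most $2kU_1U\tau^{-k}$ such points.
\end{proof}

\begin{lemma}\label{rec}
Let $(s,\Delta)$ be attainable, with $s\ge2k-2$ and $0<\kappa=\Delta/k\le0.29$. For $0<\sigma<1$, put
$$S=1-\sigma+\mu(\sigma),\quad L=1-\frac Sk,\quad\rho=2\kappa S-\sigma,\quad B=\mu(\sigma)-\frac{\sigma-\rho}\kappa.$$
Suppose that
\begin{equation}\label{cond}
0<\rho\le\sigma\quad\text{and}\quad 0<B\le\max\Bigl\{3L-6\rho,\ \frac{2(L-\rho)}{1-\kappa}\Bigr\}.
\end{equation}
Then $(s+2,\Delta-\rho+\eta)$ is attainable.
\end{lemma}

\begin{proof}
Let $(Y,W)$ be a minimal counterexample, and take $E$ from Lemma \ref{coprime}. With $N=Y^{\Delta-\rho-k}W^s$, we have
\begin{equation}\label{big}
|E|\gg P^\eps Y^\eta W^2N.
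\end{equation}
Since $(s,\Delta)$ is attainable, it follows that $W^2\le Y^{\rho-\eps/2}$.

\smallskip
\emph{Step 1: good tuples.} Draw primes $p_1,p_2,\dots$ from the free pools in order, and apply Lemma \ref{step} repeatedly. There are $O((\log P)^J)$ possible sequences of powers of two. We pigeonhole these, working back from the last prime. This gives a set $E'\subseteq E$ with $|E'|\gtrsim|E|$, and numbers $K(i)$ with
$$K(0)=1,\qquad K(i)\le K(i+1)\le M^2K(i).$$
It also gives, for each $\alpha\in E'$, a family of \emph{good} tuples that contains the empty tuple and is closed under taking initial segments. A good $i$-tuple with product $m$ satisfies $|F_{Y/m}(m^k\alpha)|\gg K(i)/W$, and it extends to a good $j$-tuple with probability $\gtrsim K(i)/K(j)$. We identify tuples with their products.

Define $t(x)$ by $Y^{t(x)}=K([x\log Y/(k\log M)])$. This function is non-decreasing, with jumps $O(\delta)$. We can therefore choose $B'\in[0,B]$ so that one of the following holds:
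\begin{itemize}
\item[(i)] $B'=B\le3L-6\rho$;
\item[(ii)] $B'=0$ and $(1-\kappa)B\le2(k-1)t(1-\sigma)$;
\item[(iii)] $(1-\kappa)B\le2(L-\rho)$ and $(1-\kappa)(B-B')=2(k-1)t(1-\sigma+B')+O(\delta)$.
\end{itemize}
Group the first primes into consecutive blocks with products $b_1,b_2,l,v$, where
$$b_1^k\approx b_2^k\approx Y^{B'/2},\qquad l^k\approx Y^{1-\sigma},\qquad v^k\approx Y^{\mu(\sigma)-B'}.$$
This is possible because $S/k\le1/3$. Put $b=b_1b_2$. Let $K_1$ and $K_2$ be the values of $K(i)$ at the ends of the blocks $l$ and $v$, so that $K_1\le K_2$ and $K_1\approx Y^{t(1-\sigma+B')}$. Our hypotheses give $2(k-1)\kappa/(1-\kappa)\le k-3\le s-k-1$. Hence in all three cases
\begin{equation}\label{slack}
Y^{\kappa(B-B')}\lesssim K_1^{s-k-1}.
\end{equation}

\smallskip
\emph{Step 2: two multipliers.} Fix $\alpha\in E'$. Discard those $l$ for which the conditional probability that $bl$ is good is less than half its average. Let $b'$ be an independent copy of $b$. With probability $\gtrsim1/K_2$, the tuple $b'lv$ is good and $l$ has not been discarded. For such a tuple, $bl$ is good with probability $\gtrsim1/K_1$. Write $b=gc$ with $g=(b,b')$, and note that $b'$ has $O(1)$ divisors.

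By averaging over $\alpha$, we can now fix $b',l,v,g$ and a set $E''\subseteq E'$ with $|E''|\gtrsim|E|/K_2$, such that the following holds for all $\alpha\in E''$. The tuple $b'lv$ is good, and with probability at least $4\tau$ the number $c$ is coprime to $b'$ and $gcl$ is good. Here $\tau\approx g/K_1$, so that $g\lesssim K_1$. Call such a pair $(\alpha,c)$ \emph{suitable}. For a large constant $C$, put
$$\cE_1=E_{Y/(gcl)}(CW/K_1),\qquad\cE_2=E_{Y/(b'lv)}(CW/K_2).$$
A suitable pair has $(gcl)^k\alpha\in\cE_1$ and $\beta=(b'lv)^k\alpha\in\cE_2$. The sum that defines $\cE_2$ has length $\approx Y^L$ and is prime to every $c$.

\smallskip
\emph{Step 3: the short side.} We claim that there are a value of $c$, a set $\cL\subseteq\cE_2$ and a set $\cE\subseteq E''$ with these properties. For $\alpha\in\cE$, the pair $(\alpha,c)$ is suitable and $\beta\in\cL$. Each $c$-fibre contains at most $n$ points of $\cL$. Finally,
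\begin{equation}\label{claim}
|\cE|\gtrsim\frac{|E|}{K_1K_2},\qquad n\lesssim\frac{W^2}{K_2^2}\,Y^\eta\Bigl(\frac{K_1}g\Bigr)^k.
\end{equation}
In cases (i) and (ii), take $\cL=\cE_2$ and choose $c$ by averaging. In case (ii) we have $c=1$ and $n=1\ll(W/K_2)^2$. In case (i), suppose that a $c$-fibre contains $n$ points of $\cE_2$. Cauchy's inequality and Lemma \ref{sieve}, with $\rho/L$ in place of $\sigma$, give
$$(nK_2/W)^2\lesssim n+n^2Y^{-\rho}.$$
Since $W^2\le Y^{\rho-\eps/2}$, we obtain $n\lesssim(W/K_2)^2$.

In case (iii), split $c=c_1c_2$ according to the blocks $b_1$ and $b_2$. Fix $c_1$, and hence $b_1$, so that the suitable pairs $(\alpha,c_2)$ have product measure at least $4\tau|E''|$. Apply Lemma \ref{light} to $\cE_2$ with $H\approx Y^{L-B'/2}$. The pairs with $\beta\in\cE_2^*\setminus\cL(c_2)$ have measure at most $\tau|E''|$.

Next consider those $\alpha\in E''$ for which $b_1$ is good and $\beta\notin\cE_2^*$. The map $\alpha\mapsto\beta$ is injective on $c_1$-fibres, so each $b_1$-fibre contains $O(g^kW^2K_2^{-2}H^{-1})$ such points. By \eqref{fib}, their measure is
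$$\lesssim g^kW^2K_2^{-2}Y^{B'/2-L}\cdot Y^{\Delta-k-\kappa B'/2}W^s.$$
By \eqref{big} and (iii), the ratio of this to $\tau|E''|$ is
$$\lesssim P^{-\eps}K_1^{k-1}Y^{(1-\kappa)B'/2-L+\rho}\lesssim P^{-\eps}.$$
Suitable pairs of measure at least $2\tau|E''|$ therefore have $\beta\in\cL(c_2)$. The claim follows on fixing $c_2$.

\smallskip
\emph{Step 4: the rectangle.} Put $q_0=(gl)^k$, $q_1=(b'v/g)^k$ and $q_2=c^k$. For $\alpha\in\T$, define
\begin{align*}
\cA_1&=\{a\bmod q_1:q_0q_2(\alpha+a/q_1)\in\cE_1\},\\
\cA_2&=\{a\bmod q_2:q_0q_1(\alpha+a/q_2)\in\cL\}.
\end{align*}
Let $n_1,n_2$ be the cardinalities of these sets, so that $n_2\le n$. Put $N_i=(q_0q_1q_2)^{-1}\int_\T n_i\,d\alpha$ and $\Gamma=Y^{(\sigma-\rho)/2}\ge1$. We have
$$\kappa(1-\sigma+B)=\rho-\tfrac12(\sigma-\rho),\qquad\kappa S=\rho+\tfrac12(\sigma-\rho).$$
Thus attainability and \eqref{slack} give
$$N_1=\frac{|\cE_1|}{q_0q_2}\lesssim N\Gamma K_1^{-k-1},\qquad N_2\le\frac{|\cE_2|}{q_0q_1}\lesssim N\Gamma^{-1}K_2^{-s}.$$

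If $\alpha+\sum a_i/q_i$ lies in $\cE$, then $a_1\in\cA_1$ and $a_2\in\cA_2$. Apply Lemma \ref{rect} to $F_Y^Q$ with $Q=b'clv$, integrate over $\alpha$, and use Cauchy's inequality. We obtain
$$W^{-2}|\cE|\lesssim N_1ng^kY^{-\sigma}+\bigl((N_1N_2)^{1/2}+N_1(nY^{-\sigma})^{1/2}\bigr)(1+nY^{-\sigma})^{1/2}.$$
By \eqref{claim}, one has $ng^kY^{-\sigma}\lesssim Y^\eta K_1^k(\Gamma K_2)^{-2}$. Every term on the right is therefore $\lesssim NY^\eta/(K_1K_2)$. Hence $|E|\lesssim Y^\eta W^2N$, which contradicts \eqref{big} when $\delta$ is small.
\end{proof}

\section{The minor arc contribution, II: varying the modulus}
Define
$$\lambda(\Delta)=\frac{(1+\Delta)(4k+3\Delta)}{4k(k+7+6\Delta)}$$
and
$$I(\Delta)=\int_0^\Delta\frac{dx}{\lambda(x)}=\frac{4k}{4k-3}\Bigl((k+1)\log(1+\Delta)+7(k-1)\log\Bigl(1+\frac{3\Delta}{4k}\Bigr)\Bigr).$$

\begin{lemma}\label{star}
Let $(s_0,\Delta_0)$ be attainable, with $s_0\ge2k-2$ and $0<\Delta_0\le1$. Then $(s,0)$ is attainable for every $s>s_0+I(\Delta_0)$.
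\end{lemma}

\begin{proof}
We show that $(s,\Delta)$ is attainable whenever $0<\Delta<\Delta_0$ and $s=s_0+(\Delta_0-\Delta)/\lambda(\Delta)$. The lemma follows by applying this along a fine partition and letting the final exponent tend to zero.

Put $\kappa=\Delta/k$, $\rho=2\lambda(\Delta)$, $\theta=\rho/(1+\Delta)$ and $\sigma=(2\rho-\kappa)/(1-\kappa)$. Then
\begin{equation}\label{id}
\kappa(1-\sigma)+\sigma=2\rho,\qquad 2k\theta=(1-\sigma)+(3-6\sigma).
\end{equation}
Since $k\ge12$ and $\Delta\le1$, we have $0<\sigma<0.3$ and $2\theta+\rho\le0.34$.

Let $(Y,W)$ be a minimal counterexample, and take $E$ from Lemma \ref{coprime}. Since $(s_0,\Delta_0)$ is attainable, we have
\begin{equation}\label{Wsmall}
W^2\le Y^{\rho-\eps/(s-s_0)}.
\end{equation}
We shall contradict this by finding many large values at rational distances from one point.

\smallskip
\emph{Step 1: neighbours.} Fix a free pool, and let $p$ run over it. Let $\nu(\alpha)$ count the pairs $(p,a)$ with $0\le a<p$ and $\alpha+a/p\in E_Y(W)$. If $u(d)$ are the Fourier coefficients of the indicator of $E_Y(W)$, then
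$$\int_{E_Y(W)}\nu(\alpha)\,d\alpha=\sum_{d\in\Z}|u(d)|^2\sum_{p\mid d}p\ll M^{1+\delta}|E|.$$
For $d=0$ we used $|E_Y(W)|\ll W^2/Y$, which follows from Parseval's identity. An integer with $0<|d|\le P^{4k}$ has $O(1)$ prime factors in the pool. Larger $d$ are negligible, since $E_Y(W)$ is a union of $O(P^k)$ intervals and so $u(d)\ll P^k/|d|$. Thus $\nu(\alpha)\le M^{1+2\delta}$ on all of $E$ except a set of measure $O(M^{-\delta}|E|)$.

By Lemma \ref{step}, there are a number $K\ge1$ and a set $E_0\subseteq E$ with $|E_0|\gg|E|/\log P$ such that the following holds. Each $\alpha\in E_0$ has $\nu(\alpha)\le M^{1+2\delta}$, and $p^k\alpha\in E_{Y/p}(2W/K)$ with probability $\gg1/(K\log P)$. Call such primes good for $\alpha$, and put $U=M^{\Delta-\delta}K^{s-1}$.

Let $E_{i+1}$ consist of those $\alpha\in E_i$ for which at least half of the good primes, counted by probability, have at least $U$ points of $E_i$ in the $p$-fibre of $\alpha$. For fixed $p$, minimality and \eqref{fib} show that the $\alpha\in E_i$ for which $p$ is good but lacks this property have measure
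$$\ll UM^{-\Delta}K^{-s}|E|=M^{-\delta}K^{-1}|E|.$$
Averaging over $p$ gives $|E_i\setminus E_{i+1}|\ll M^{-\delta}(\log P)|E|$. Hence $E_r$ is non-empty, where $r=[\theta\log Y/\log M]\le J$.

In particular $U\le M^{k(1+\delta)}$, so that $K\le M^{2/3}$. Each point $\alpha$ of $E_{i+1}$ has $\gg M/(K\log P)$ primes with the above property. It therefore has at least $T=[M^{1+\Delta-3\delta}]$ neighbours $\alpha+a/p^k\in E_i$ such that $p^2$ divides the reduced denominator of $a/p^k$, and $p$ avoids any $r$ prescribed primes.

Start at a point $\alpha\in E_r$ and take $r$ steps with distinct primes, allowing exactly $T$ choices at each step. This gives $R=T^r\approx Y^\rho$ paths. Each path $\pi$ ends at a point $\alpha+\gamma_\pi\in E$. Let $Q_\pi\lesssim Y^\theta$ be the product of its primes. Each of them occurs at least twice in the denominator of $\gamma_\pi$.

\smallskip
\emph{Step 2: the Gram matrix.} Put
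$$f(\pi,\pi')=\frac1Y\sum_{x\le Y,\ (x,Q_\pi Q_{\pi'})=1}e\bigl((\gamma_\pi-\gamma_{\pi'})x^k\bigr).$$
Since $|F_Y^{Q_\pi}(\alpha+\gamma_\pi)|\ge1/(2W)$, this matrix has operator norm $\gg R/W^2$. We show that the norm is $\lesssim1$, which contradicts \eqref{Wsmall}.

Call $\pi$ and $\pi'$ equivalent if $\gamma_\pi-\gamma_{\pi'}$ has squarefree denominator. Equivalent paths have the same $Q_\pi$, and each value of $\gamma_\pi$ comes from at most $r!$ paths. By Parseval's identity modulo $Q_\pi$, the block belonging to an equivalence class has norm $O(1)$. It remains to fix $\pi$ and sum $|f(\pi,\pi')|$ over inequivalent $\pi'$.

Let $r_0=[(1-\sigma)\log Y/(k\log M)]$, which is at most $r$ by \eqref{id}. Let $q_0\approx Y^{1-\sigma}$ be the $k$th power of the product of the last $r_0$ primes of $\pi'$. Write $\gamma_\pi-\gamma_{\pi'}=a_0/q_0+a/q$, with $(q,aq_0)=1$. If $q^\sharp\le Y^{2\sigma}$, then the first bound of Lemma \ref{weyl} gives
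$$f(\pi,\pi')\lesssim Y^{2\theta+(1+\sigma)/2-1}\le Y^{-\rho}.$$
These paths contribute $\lesssim1$.

For the other paths, fix the first $r-r_0$ steps and the last $r_0$ primes. This fixes $q_0$ and $a/q$, and the path is then determined by $a_0$. Let $m$ be the product of the primes of $Q_\pi Q_{\pi'}$ that do not divide $q_0$. By \eqref{id}, we have $m^k\lesssim Y^{3-6\sigma}$. Apply \eqref{pars}, and extend the sum on its right side to all classes modulo $q_0$, so that only conditions modulo $m$ remain. With $\Psi(z)=z^k$ and $\cC$ running over the colours modulo $m$, we get
$$\sum_{a_0}|f(\pi,\pi')|^2\ll\frac{q_0}Y+\frac{q_0}{Y^2}\sum_\cC\sum_{1\le h\le Y/q_0}\Bigl|\sum_{\substack{z\le Y-hq_0\\ z\in\cC_{hq_0}}}e\bigl(ahq_0\Psi_{hq_0}(z)/q\bigr)\Bigr|.$$
The proportion of $h$ for which $q/(q,h)$ is squarefree is at most $(q^\sharp)^{-1/2}<Y^{-\sigma}$. Lemma \ref{weyl} applies to all other $h$, so the whole expression is $\lesssim Y^{-\sigma}$.

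There are $\lesssim M^{r_0}$ choices for the last $r_0$ primes. By Cauchy's inequality and \eqref{id}, the total contribution of these paths is
$$\lesssim T^{r-r_0}\bigl(T^{r_0}M^{r_0}Y^{-\sigma}\bigr)^{1/2}\lesssim RY^{-(\kappa(1-\sigma)+\sigma)/2}\lesssim1.$$
\end{proof}

\section{The major arc contribution and the proof of Theorem \ref{main}}
We start from known admissible exponents. For $14\le k\le20$ we use the values of $\Delta_{2k-2}$ from the tables of Vaughan and Wooley \cite{VW}, as recorded in \cite[\S8]{BW}. For $k=12$ and $13$ we use $\Delta_4=k-2$ and Wooley's recursion \cite{W92,W93}, according to which the exponents
$$\Delta_{s+2}=\Delta_s-\frac{2\Delta_s}{k+\Delta_s}\Bigl(1-\Bigl(\frac{k-\Delta_s}{2k}\Bigr)^k\Bigr)$$
are admissible. The resulting pairs, rounded up, are the pairs $(s,\Delta)$ in Table \ref{tab2}.

We then apply Lemma \ref{rec} repeatedly, each time with the least $\sigma$ satisfying \eqref{cond}. When $\Delta\ge3$, this is $\sigma=\rho=3\Delta/(k+3\Delta)$. When $\Delta<3$, it is found by imposing equality in the last inequality of \eqref{cond}, which is piecewise linear in $\sigma$. We arrive at the attainable pairs $(s_0,\Delta_0)$ in Table \ref{tab2}. Table \ref{tab3} shows the steps for $k=16$.

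\begin{table}[h]
\centering
\begin{tabular}{ccccccc}
\toprule
$k$&$s$&$\Delta$&$s_0$&$\Delta_0$&$s_0+I(\Delta_0)<$&$H(k)$\\
\midrule
12&24&3.1346&40&0.734&51.33&52\\
13&26&3.4152&44&0.742&55.99&56\\
14&26&4.0400&50&0.582&60.23&61\\
15&28&4.3231&54&0.601&64.99&65\\
16&30&4.6063&58&0.622&69.80&70\\
17&32&4.8887&62&0.650&74.75&75\\
18&34&5.1707&66&0.672&79.63&80\\
19&36&5.4518&70&0.694&84.53&85\\
20&38&5.7323&74&0.716&89.45&90\\
\bottomrule
\end{tabular}\\[6pt]
\caption{Initial and final attainable pairs}\label{tab2}
\end{table}

\begin{table}[h]
\centering
\begin{tabular}{ccc@{\qquad}ccc@{\qquad}ccc}
\toprule
$s$&$\Delta$&$\sigma$&$s$&$\Delta$&$\sigma$&$s$&$\Delta$&$\sigma$\\
\midrule
30&4.6063&0.4634&40&2.5615&0.3262&50&1.2471&0.2097\\
32&4.1429&0.4372&42&2.2405&0.2987&52&1.0621&0.1894\\
34&3.7058&0.4100&44&1.9500&0.2715&54&0.8966&0.1690\\
36&3.2959&0.3819&46&1.6889&0.2466&56&0.7498&0.1488\\
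38&2.9140&0.3537&48&1.4555&0.2284&58&0.6214&\\
\bottomrule
\end{tabular}\\[6pt]
\caption{The iteration for $k=16$, to four decimal places}\label{tab3}
\end{table}

Now put $s=H(k)$, and note that $s>4k$. By Lemma \ref{star} and Table \ref{tab2}, there are real numbers $2k<s_1<s_2<s$ such that $(s_1,0)$ is attainable. Let $n$ be large, put $P=n^{1/k}$ and $F=F_P$, and define
$$R(n)=\int_\T F(\alpha)^se(-n\alpha)\,d\alpha.$$
By orthogonality, $n$ is a sum of $s$ positive $k$th powers whenever $R(n)>0$.

We use the truncated restriction estimate for $k$th powers, proved by Henriot and Hughes \cite{HH} by the method of Bourgain \cite{B}. It supplies $c=c(k)>0$ such that, for every sum $F$ of length $P$ and every $s_2>2k$,
$$\int_{|F|\ge P^{-c}}|F|^{s_2}\,d\alpha\ll P^{-k}.$$
Fix $J$ so that \eqref{att} holds for $(s_1,0)$ with $\eps=c(s_2-s_1)$. A dyadic dissection shows that the set where $|F|<P^{-c}$ also contributes $O(P^{-k})$. Hence
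\begin{equation}\label{mom}
\int_\T|F|^{s_2}\,d\alpha\ll P^{-k}.
\end{equation}

Let $\mathfrak N(Q)$ be the union of the arcs $|\alpha-a/q|\le QP^{-k}$ with $q\le Q$ and $(a,q)=1$. We bound $F$ off these arcs by K\'atai's argument \cite{K}. Let $\ell,\ell'$ run over the primes up to a fixed bound, and put $\Lambda=\sum1/\ell$. The Tur\'an--Kubilius inequality, applied to the variable $z$ in the definition of $F$, gives
$$F(\alpha)=\frac1{\Lambda P}\sum_x\omega(x)\sum_{\ell\le P/x}e(\alpha(\ell x)^k)+O(\Lambda^{-1/2}).$$
By Cauchy's inequality,
$$|F(\alpha)|^2\ll\frac1\Lambda+\frac1P\sum_{\ell'<\ell}\Bigl|\sum_{x\le P/\ell}e\bigl(\alpha(\ell^k-\ell'^k)x^k\bigr)\Bigr|.$$
By Weyl's inequality and the classical major arc estimates \cite[Chapters 2 and 4]{V97}, one of these Weyl sums can have order $P$ only if $\alpha\in\mathfrak N(Q)$ for a bounded $Q$. Since $\Lambda$ may be taken as large as we please,
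\begin{equation}\label{sup}
\lim_{Q\to\infty}\ \limsup_{P\to\infty}\ \sup_{\alpha\notin\mathfrak N(Q)}|F(\alpha)|=0.
\end{equation}

Finally, fix $Q$, and let $\alpha=a/q+\xi P^{-k}$ lie in $\mathfrak N(Q)$. For large $P$, each $m$ in the definition of $F$ is coprime to $q$, and the sum over $z$ has length at least $M^{1/4}$. Sorting $z$ into classes modulo $q$, we find that
$$F(\alpha)=\frac1q\sum_{r=1}^qe(ar^k/q)\int_0^1e(\xi y^k)\,dy+o(1).$$
Integrate over $\mathfrak N(Q)$, use \eqref{mom} and \eqref{sup} on the complement, and then let $Q\to\infty$. This gives
$$P^kR(n)=\frac{\Gamma(1+1/k)^s}{\Gamma(s/k)}\,\mathfrak S(n)+o(1),$$
where $\mathfrak S(n)$ is the singular series for sums of $s$ $k$th powers. Since $s\ge4k$, this series converges absolutely and uniformly in $n$, and $\mathfrak S(n)\gg1$ (see \cite[Chapter 4]{V97}). Thus $R(n)>0$ for all large $n$, and Theorem \ref{main} follows.

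\end{document}
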